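# The size of the giant component for arbitrary degree sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to $o(n)$, the order of the largest component of a uniformly random simple graph with given degrees. We need no moment condition and no bound on the maximum degree. We assume only that the total degree of the vertices of degree other than 2 tends to infinity. This answers a question of Joos, Perarnau, Rautenbach and Reed. The Molloy–Reed formula is false in this generality, and the correct formula comes from a maximum entropy problem. We solve the same problem for bipartite graphs, and for the irreducible multipartite graphs of Gamarnik and Misra. The main tool is an estimate, valid for every degree sequence with $m$ edges, of the logarithm of the number of realisations, with error $O(m^{3/4}\log m)$.

## 1. Introduction

Let $G$ be uniform among the simple graphs with degrees $d_1,\dots,d_n\ge1$. Write $m$ for the number of edges, $\Delta$ for the maximum degree, and $L_1\ge L_2$ for the orders of the two largest components. Put
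$$M=\sum_{v:\,d_v\ne2}d_v .$$
Asymptotic statements about random quantities hold in probability.

### Previous results

Under regularity conditions, Molloy and Reed [MR1, MR2] proved that
$$L_1=\sum_v(1-\xi^{d_v})+o(n),\tag{1}$$
where $\xi$ is the least root in $[0,1]$ of $\sum_v d_v\xi^{d_v-1}=2m\,\xi$. Janson and Luczak [JL] weakened the conditions. Bollobás and Riordan [BR] reduced them, essentially, to uniform integrability of the degrees.

Joos, Perarnau, Rautenbach and Reed [JPRR] decided whether a giant component *exists* for every degree sequence with $M\to\infty$. They asked, under "Future Directions", whether its *size* can also be determined for arbitrary degree sequences. Addario-Berry, Reed and Yap [ARY] recently proved that it is unique, and bounded its diameter and mixing time.

For multipartite graphs, Gamarnik and Misra [GM] found the threshold and the size, assuming irreducibility and convergent second moments. Maitra [Ma] studies existence without irreducibility, again with convergent second moments.

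### New results

Our answer is simplest when $\Delta=o(n)$. Let $h$ be the binary entropy function. The *maximum entropy matrix* [BH, CDS] is the symmetric matrix $(p_{uv})_{u\neq v}$ with entries in $[0,1]$ and row sums $d_u$ that maximises $\sum h(p_{uv})$. Let
$$W=\sum_{u\ne v}\frac{p_{uv}}{1-p_{uv}}\in[2m,\infty],$$
the sum being over ordered pairs.

**Theorem 1.** *Suppose $M\to\infty$ and $\Delta=o(n)$. Then $L_2=o(n)$, and (1) holds with $\xi$ the least root in $[0,1]$ of*
$$\sum_v d_v\xi^{d_v-1}=W\xi .$$
*Here $\xi=0$ if $W=\infty$.*

So the sum of the edge probabilities, $2m$, must be replaced by the sum of the edge odds.

For example, take $k^2$ leaves and $k$ vertices of degree $k$. Then $L_1/n$ tends to the root $0.5698\ldots$ of $u^3=(1-u)^2$, while the Molloy–Reed formula gives $1/2$. With $k^{3/2}$ vertices of degree $k^{1/2}$ instead, the limit is $1/2$. Thus the limiting degree distribution and the mean degree do not determine the answer.

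Section 2 states the general results:

- Theorem 2 counts the realisations of an arbitrary degree sequence.
- Theorem 3 determines $L_1$ for irreducible multipartite sequences, with no condition on moments or on $\Delta$.
- Theorem 4 treats the reducible bipartite sequences.

For graphs and bipartite graphs this leaves out only degenerate sequences, for which $L_1/n$ need not be concentrated. For other reducible multipartite sequences we find the local limit (Proposition 7) but make no claim about $L_1$.

## 2. The general statements

### 2.1 An entropy problem

Consider a feasible degree sequence with $m\geq1$ edges on at most $n$ vertices, either for graphs (one side) or for bipartite graphs (two sides). Zero degrees are allowed here. Fix an integer $t\ge3\sqrt m$. On each side, call the $t$ vertices of largest degree *hubs* (all vertices, if there are fewer). The other vertices are *ordinary*, and have degree at most $2m/t$.

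A *plan* consists of:

- a number $p_e\in[0,1]$ for each possible edge $e$ between two hubs;
- for each ordinary $v$, a probability law $\mu_v$ on the sets $S$ of at most $d_v$ hubs to which $v$ may be joined.

We require $\sum_{e\ni u}p_e+\sum_v\mu_v(u\in S)=d_u$ for every hub $u$. Call $k_v=d_v-|S|$ the number of *free* half-edges at $v$, and put $\ell=\sum_v\mathbb E_{\mu_v}k_v$. The value of the plan is
$$F=\sum_e h(p_e)+\sum_v\big(\operatorname{Ent}(\mu_v)-\mathbb E_{\mu_v}\log k_v!\big)+\varphi(\ell).$$
Here $\operatorname{Ent}$ is Shannon entropy, $\varphi(\ell)=\frac\ell2\log\frac\ell e$ for graphs, and $\varphi(\ell)=\frac\ell2\log\frac\ell{2e}$ for bipartite graphs.

**Theorem 2.** *There is a unique plan $(p^*,\mu^*)$ of maximum value $F^*$. Let $\Lambda$ be one more than the largest ordinary degree, with $\Lambda=1$ if there is no ordinary vertex. The number $N$ of simple realisations satisfies*
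$$\log N=F^*+O\big(\Lambda\sqrt m\log n+t\log(2+m/t)\big).$$

Deleting isolated vertices and taking $t\approx3m^{3/4}$ gives error $O(m^{3/4}\log m)$.

Taking $t=3n$ gives $\log N\ge\sum_{u<v}h(p_{uv})-O(n\log(2+m/n))$ for every graphical sequence. This proves the main conjecture of Mehrdad [Me], who obtained it with an extra factor $\log n$. For the giant component we need the smaller error $o(n)$ when $m=O(n)$.

### 2.2 Multipartite graphs

Let $V=V_1\cup\dots\cup V_q$, with $q$ fixed and $|V|=n$. A *colour* is an ordered pair $c=(i,j)$, possibly with $i=j$, and $\bar c=(j,i)$. Each $v\in V_i$ has a prescribed number $d_v^c$ of neighbours in $V_j$, and $d_v^c=0$ for $v\notin V_i$. Write $\mathbf d_v=(d_v^c)_c$, and assume that the total degree $d_v$ is at least 1. Put $m_c=\sum_vd_v^c$ and discard the colours with $m_c=0$.

Let $G$ be a uniform simple realisation. A *$c$-edge* is an edge directed from its *tail* in $V_i$ to its *head* in $V_j$. The edges between $V_i$ and $V_j$ form a *layer*. Different layers are independent.

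**Convention.** We assume that the set of colours is fixed and that all deterministic limits mentioned below exist. This can always be arranged by passing to a subsequence. In particular, each layer is *sparse* ($m_c=O(n)$) or *dense* ($m_c/n\to\infty$). Let $\pi(\mathbf d)$ be the limiting frequency of the degree vector $\mathbf d$.

Write $c\to c'$ if
$$\sum_v\min\big\{d_v^{\bar c},\,(d_v^{c'}-\mathbf 1_{c'=\bar c})_+\big\}=\Omega(n).\tag{2}$$
The sequence is *irreducible* if every colour leads to every colour, itself included, by a nonempty path of arrows. Under the hypotheses of [GM] this is their irreducibility condition.

Fix $t$ with $n^{3/4}\le t=o(n)$, and take the optimal plan in each sparse layer. Let $\mathbf k_v=(k_v^c)_c$ have independent coordinates with the laws given by these plans. Set $k_v^c=0$ if the layer is dense or $v$ is one of its hubs. Define
$$\nu(\mathbf d,\mathbf k)=\lim\frac1n\sum_{v:\,\mathbf d_v=\mathbf d}\mathbb P(\mathbf k_v=\mathbf k),\qquad \lambda_c=\lim\frac1n\sum_v\mathbb Ek_v^c,$$
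$$g(\mathbf s)=\sum_{\mathbf d}\nu(\mathbf d,\mathbf d)\prod_cs_c^{d^c}.$$
Let $\boldsymbol\xi$ be the least nonnegative solution of $\lambda_c\xi_c=\frac{\partial g}{\partial s_{\bar c}}(\boldsymbol\xi)$, and put $\theta=1-g(\boldsymbol\xi)$.

**Theorem 3.** *Suppose the sequence is irreducible and $M\to\infty$. Then $L_2=o(n)$, and the following hold.*

*(a) If $M=\Omega(n)$, then $L_1/n\to\theta$. Moreover, $\theta>0$ if and only if the degrees are not uniformly integrable, or the matrix*
$$\Big(\sum_{\mathbf d}d^{\bar c}(d^{c'}-\mathbf 1_{c'=\bar c})\pi(\mathbf d)\Big/\sum_{\mathbf d}d^{\bar c}\pi(\mathbf d)\Big)_{c,c'}$$
*has an infinite entry or spectral radius greater than 1.*

*(b) If $M=o(n)$, let $\sigma_k=\lim k\,|\{v:d_v=k\}|/M$ for $k\ne2$. Then $L_1/n\to1-\xi^2$, where $\xi$ is the least root in $[0,1]$ of $\xi=\sum_{k\ne2}\sigma_k\xi^{k-1}$.*

For $q=1$, irreducibility fails only if $\sum_v(d_v-1)=o(n)$, and then $L_1\le2+\sum_v(d_v-1)=o(n)$. So Theorem 3 settles every sequence of graphs with $M\to\infty$. That condition cannot be dropped, as 2-regular graphs show.

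### 2.3 The remaining bipartite sequences

Let $G$ be bipartite with sides $A,B$. If irreducibility fails then, after exchanging the sides if necessary, the set $A'$ of non-leaves in $A$ has total degree $a=o(m)$, and $m=\Theta(n)$. These $a$ edges can still create a giant component.

Give $j\in B$ *mass* $w_j=d_j/m$. Let $\Delta_A$ be the largest degree in $A$, and let $\tau$ be the mass of $B$ outside its $\Delta_A$ most massive vertices. When $\lim\tau>0$, we use the following notation.

- For $i\in A'$, the $S_i$ are independent $d_i$-subsets of $B$, with $\mathbb P(S_i=S)\propto\prod_{j\in S}w_j$.
- $\alpha_d=\lim|\{i\in A':d_i=d\}|/a$ and $\chi_d=\lim d!\,e_d(w)$, where $e_d$ is the elementary symmetric polynomial.
- Call $i\in A'$ *big* if $d_i>D_n$. Here $D_n\to\infty$ so slowly that the other vertices of $A'$ have total degree $(\sum d\alpha_d+o(1))a$.
- $x_j=aw_j$, and $h_j$ is the probability that $j$ lies in no $S_i$ with $i$ big.
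- $(X,H)\in[0,\infty]\times[0,1]$ is the limit in law of $(x_J,h_J)$, where $J$ has law $w$.

**Theorem 4.** *Suppose $a\to\infty$ and $a=o(m)$. Then $L_2=o(m)$. If $\tau\to0$, then $L_1/m\to1$. Otherwise $L_1/m\to1-\xi$, where $\xi$ is the least nonnegative root of*
$$\xi=\mathbb E\Big[H\exp\Big(-X\sum_{d:\,\alpha_d>0}d\alpha_d\frac{\chi_{d-1}-\xi^{d-1}}{\chi_d}\Big);\ X<\infty\Big].\tag3$$

If $a$ is bounded, $G$ is a star forest with boundedly many extra edges, and $L_1/n$ can have a random limit.

## 3. Counting: proof of Theorem 2

### 3.1 Polytopes of large entropy have many vertices

The next lemma optimises a random linear functional, in the spirit of Barvinok and Samorodnitsky [BS]. It requires no lower bound on the coordinates of $\mu$. This is why extreme degree sequences cause no difficulty.

**Lemma 5.** *Let a set $\Omega$ of size $T$ be partitioned into blocks $\Omega_i$. Let $w:\Omega\to(0,\infty)$, $a:\Omega\to\mathbb R^r$ and $b\in\mathbb R^r$. Let $P$ be the polytope of vectors $x\ge0$ that sum to 1 on each block and satisfy $\sum_\omega x(\omega)a(\omega)=b$. Write $w^x=\prod_\omega w(\omega)^{x(\omega)}$. For every $\mu\in P$,*
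$$\sum_{x\text{ vertex of }P}w^x\ \ge\ \tfrac12(2T)^{-4r}e^{\Phi},\qquad\text{where }\ \Phi=\sum_\omega\mu(\omega)\log\frac{w(\omega)}{\mu(\omega)} .$$

*Proof.* Discard those of the $r$ constraints that are redundant. Let the $\gamma(\omega)$ be independent standard Gumbel variables. With probability at least $1/2$, all satisfy $|\gamma(\omega)|\le\log4T$.

Maximise $\sum x(\omega)(\log w(\omega)+\gamma(\omega))$ over $P$. This linear programme has an optimal basis. Its dual vector $\beta$ has the property that every basic element maximises $\log w+\gamma+\langle\beta,a\rangle$ within its block. A basis contains one element of each block and at most $r$ more. Let $I$ be the set of blocks that it meets more than once. Then $|I|\le r$, and $\beta$ is determined by the basis and the values of $\gamma$ on the blocks in $I$.

Fix a feasible basis, with vertex $x$. We bound the probability that it is optimal and all $|\gamma|\le\log4T$. Condition on $\gamma$ on the blocks in $I$, which fixes $\beta$. Put $Z_i=\sum_{\Omega_i}we^{\langle\beta,a\rangle}$. For $i\in I$, the event requires
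$$Z_i\le16T^3\,w(\omega)e^{\langle\beta,a(\omega)\rangle}\quad\text{for every basic }\omega\in\Omega_i .$$
For $i\notin I$, the unique basic element $\omega$ is the maximiser with probability $w(\omega)e^{\langle\beta,a(\omega)\rangle}/Z_i$, independently over $i$. So the probability is at most
$$(16T^3)^r\,w^x\,e^{\langle\beta,b\rangle}\Big/\prod_iZ_i\ \le\ (16T^3)^r\,w^xe^{-\Phi},$$
by Gibbs' inequality. Each vertex comes from at most $T^r$ bases. Sum over the bases. ∎

### 3.2 The upper bound

A *skeleton* is a simple graph of permitted edges, each meeting a hub, in which hubs have their full degree and each ordinary $v$ has some degree $d_v-k_v\le d_v$. Its $\ell=\sum k_v$ free half-edges can be paired in $\Pi(\ell)$ ways, where $\Pi(\ell)=(\ell-1)!!$, or $(\ell/2)!$ in the bipartite case. Thus $\log\Pi(\ell)=\varphi(\ell)+O(\log n)$.

Give the skeleton weight $\Pi(\ell)/\prod k_v!$, and let $Z$ be the total weight of all skeletons. Form a random multigraph $\widetilde G$ by choosing a skeleton proportionally to its weight and then pairing the free half-edges uniformly. Every simple realisation has probability $1/Z$. Hence $\widetilde G$ is simple with probability $N/Z$, and conditionally on this it is uniform.

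Let $\mathcal A$ be a nonempty family of skeletons with a common value of $\ell$. The marginals of a weight-biased member of $\mathcal A$ form a plan, of value $F_{\mathcal A}$ say. Subadditivity of entropy gives
$$\log(\text{weight of }\mathcal A)\le F_{\mathcal A}+O(\log n).\tag4$$
Summing over $\ell$ gives $\log N\le\log Z\le F^*+O(\log n)$.

### 3.3 The lower bound

Put $s=\Lambda\sqrt m$, so that $\Lambda^2=O(s)$. Group the hubs into *classes* by side and degree. There are $O(\sqrt m)$ classes. Call a multigraph *nearly simple* if it has no loop or multiple edge at a hub, and becomes simple on deleting at most $Cs$ edges. Here $C$ is a large absolute constant.

**Step 1: many almost integral plans.** Fix an optimal plan, with $\ell=\ell^*$. Apply Lemma 5 with a block $\{0,1\}$ of unit weights for each hub pair, and a block of sets $S$ with weights $1/(d_v-|S|)!$ for each ordinary $v$. Impose only the total degree of each class and the equation $\ell=\ell^*$. Then $r=O(\sqrt m)$ and $T=n^{O(\Lambda)}$, so
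$$\sum_xw^x\ge e^{F^*-\varphi(\ell^*)}n^{-O(s)}.\tag5$$
Each vertex $x$ has at most $2r$ fractional coordinates, lying in at most $r$ blocks.

**Step 2: pairing.** Given $x$, weight each pair meeting a hub by its marginal. Set aside the remaining degree of the ordinary vertices with fractional blocks. Also set aside $O(s)$ further free half-edges, so that the rest can be paired.

A uniform pairing of the rest has $O(\Lambda^2)$ loops and pairs of parallel edges in expectation. Each multigraph comes from at most $\prod k_v!$ pairings. By Markov's inequality we obtain at least $w^xe^{\varphi(\ell^*)}n^{-O(s)}$ multigraphs $\Gamma$ with $O(s)$ loops and repeated edges.

Put the degree that was set aside on fractional loops or, in the bipartite case, greedily on $O(s)$ pairs of ordinary vertices. We now have a weighted multigraph with correct ordinary degrees, correct class totals, and $O(s)$ non-integer weights.

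**Step 3: rounding.** We use the classical half-integrality argument. Regard each class and each ordinary vertex as one node. Let each weight vary between its floor and its ceiling, keep all node degrees fixed, and pass to an extreme point.

The pairs with non-integer weight then have linearly independent incidence vectors. Since node degrees are integers, they form node-disjoint odd cycles, with all fractional parts equal to $1/2$. (A loop counts as an odd cycle.) In the bipartite case there are none. In general their number is even, because the total weight $m$ is an integer.

Pair up the cycles. For each pair, choose a node on each of the two cycles, and vertices $u,v$ in these nodes. Add 1 to the weight of $uv$ if it is zero, and subtract 1 otherwise. Round each cycle alternately up and down, starting at the chosen node, so as to restore the node degrees.

The result is a nearly simple multigraph with correct ordinary degrees and class totals. It arises from at most $n^{O(s)}$ pairs $(x,\Gamma)$. Indeed, a vertex $x$ is determined by its support, so it suffices to specify its fractional coordinates' positions and $O(s)$ edge changes. By (5), there are at least $e^{F^*}n^{-O(s)}$ such multigraphs.

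**Step 4: balancing.** Let $\mathcal N(d')$ count the nearly simple multigraphs with degrees $d'$. Suppose hubs $u,u'$ of one class have $d'_u\ge d'_{u'}+2$. Consider the other vertices adjacent to exactly one of $u,u'$, and fix everything except how these are divided between $u$ and $u'$. The number of divisions is a binomial coefficient, which does not decrease when one unit of degree moves from $u$ to $u'$.

Hence $\mathcal N(d')\le\mathcal N(d)$ for every $d'$ arising in Step 3. There are at most $\binom{2m+2t}{2t}=e^{O(t\log(2+m/t))}$ such sequences $d'$.

**Step 5: repair.** Take a nearly simple multigraph with degrees $d$, and a loop or repeated edge $vv'$. Since $t>4m/t$, some hub $u$ on the side of $v$ is adjacent to neither $v$ nor $v'$. It has at least $d_v$ distinct neighbours, whereas $v$ has fewer than $d_v$ distinct neighbours other than itself. So $u$ has a neighbour $u'\ne v$ not adjacent to $v$.

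Replace $vv',uu'$ by $uv',vu'$. This removes one defect and creates none. Therefore $\mathcal N(d)\le Nn^{O(s)}$. Together with Steps 3 and 4, this proves the lower bound.

### 3.4 Uniqueness and stability

The function $F$ need not be concave, since $\varphi$ is convex. The following lemma completes the proof of Theorem 2.

**Lemma 6.** *The optimal plan is unique. Every plan of value at least $F^*-\delta$ satisfies*
$$|\ell-\ell^*|\le\sqrt{8m\delta},\qquad\sum_v\|\mu_v-\mu_v^*\|_1^2\le4\delta+8\sqrt{8m\delta}.$$

*Proof.* Let $f(\ell)$ be the maximum of $F-\varphi$ over plans with the given $\ell$. It is continuous on its domain, a subinterval of $[0,2m]$. By convex duality,
$$f(\ell)=\inf_{y,z>0}\Big[\sum_{uu'}\log(1+y_uy_{u'})-\sum_ud_u\log y_u+\sum_v\log A_v(y,z)-\ell\log z\Big].$$
Here $u,u'$ are hubs, and
$$A_v=\sum_S\frac{z^{d_v-|S|}}{(d_v-|S|)!}\prod_{u\in S}y_u=\prod_u\Big(1+y_u\frac{\partial}{\partial z}\Big)\frac{z^{d_v}}{d_v!},$$
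with the product over the hubs to which $v$ may be joined.

Each operator $1+y\,\partial/\partial z$ preserves real-rootedness. So $\log A_v$ is concave in $z>0$. Substituting $z=z'\ell$ shows that $f(\ell)+\ell\log\ell$ is an infimum of concave functions of $\ell$, and is therefore concave. Since $(\varphi-\ell\log\ell)''=-1/(2\ell)\le-1/(4m)$, we get
$$F^*-f(\ell)-\varphi(\ell)\ge(\ell-\ell^*)^2/(8m).$$
This gives the first bound. Uniqueness follows, because $F$ is strictly concave when $\ell$ is fixed.

Now consider the midpoint of the given plan and the optimal one. By Pinsker's inequality, its entropy terms exceed the average of those of the two plans by at least $\frac18\sum\|\mu_v-\mu^*_v\|_1^2$. Its term $\varphi$ falls below the average by at most $|\ell-\ell^*|$. Its value is at most $F^*$, which gives the second bound. ∎

## 4. The local limit

Return to the setting of Section 2.2. *Switching* two $c$-edges $(a,b),(x,y)$ means replacing them by $(a,y),(x,b)$. It is *valid* if the result is simple, which always holds for edges in different components. Valid switching is injective on triples consisting of a graph and two of its $c$-edges. Thus the expected number of switchable pairs of a given kind is at most the expected number of pairs that could result from them.

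As a first application, fix $D$ and a dense layer. An edge whose ends both have degree at most $D$ can be switched with $m_c-O(Dn)$ edges. Both new edges have an end of degree at most $D$, and there are at most $(Dn)^2$ such pairs. Hence
$$\text{a dense layer has }o(n)\text{ edges with both ends of degree at most }D.\tag6$$

Define a random tree $\mathbf T$ with coloured edges as follows. Each vertex is either *plain*, with a type $(\mathbf d,\mathbf k)$, or a leaf marked $\infty$.

- The root has type $(\mathbf d,\mathbf k)$ with probability $\nu(\mathbf d,\mathbf k)$, and is marked $\infty$ otherwise.
- A plain vertex has $d^c$ half-edges of colour $c$, of which $k^c$ are free. Half-edges that are not free lead to $\infty$-leaves.
- Each unused free half-edge of colour $c$ is independently joined to a free $\bar c$-half-edge of a new vertex of type $(\mathbf d,\mathbf k)$, with probability $k^{\bar c}\nu(\mathbf d,\mathbf k)/\lambda_c$. With the remaining probability it leads to an $\infty$-leaf.

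For $\lambda_c>0$, let $Q_c$ be the law of the subtree reached through a free half-edge of colour $c$. Call a tree *small* if it is finite and has no $\infty$-leaf. The usual recursion gives $\xi_c=Q_c(\text{small})$ and $\theta=\mathbb P(\mathbf T\text{ is not small})$.

The *$(R,D)$-exploration* from a vertex records colours and degree vectors to depth $R$. A vertex of degree greater than $D$ is not explored, and each edge to it is recorded as leading to a new $\infty$-leaf.

**Proposition 7.** *For every multipartite degree sequence, irreducible or not, and all fixed $R,D$, the empirical law of the $(R,D)$-explorations of $G$ converges in probability to the corresponding law for $\mathbf T$.*

*Proof.* Replace each sparse layer by $\widetilde G$. By Section 3, all these layers are simple with probability $e^{-o(n)}$. So we may ignore events of probability $e^{-\Omega(n)}$.

Consider one such layer, and any functions $g_v$ with values in $[0,1]$. We claim that, outside an event of probability $e^{-\Omega_\varepsilon(n)}$,
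$$|\ell-\ell^*|\le\varepsilon n,\qquad\Big|\sum_v\big(g_v(k_v)-\mathbb E_{\mu_v^*}g_v(k_v)\big)\Big|\le\varepsilon n .$$
Split the offending skeletons according to $\ell$ and the sign of the deviation. By Lemma 6, the plan of each family has value at most $F^*-\Omega_\varepsilon(n)$. The claim follows from (4) and $Z\ge e^{F^*-o(n)}$.

Apply the claim one layer at a time. It shows that the empirical law of the types approaches $\nu$, and that the numbers of free half-edges, divided by $n$, approach $\lambda_c$.

Condition on such skeletons, and on dense layers satisfying (6). Hubs of degree at most $D$ meet $o(n)$ edges. So, with $o(n)$ exceptions, a non-free half-edge at a vertex of degree at most $D$ leads to a vertex of degree greater than $D$. Colours with $\lambda_c=0$ have $o(n)$ free half-edges.

Expose the pairings one edge at a time from a uniform root. The exploration takes boundedly many steps. With probability $1-o(1)$ it meets none of these exceptional half-edges and closes no cycle. Its transition probabilities converge to those of $\mathbf T$.

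Finally, a switching in a pairing changes $O_{R,D}(1)$ explorations. Azuma's inequality therefore gives concentration with failure probability $e^{-\Omega(n)}$. ∎

## 5. From large components to one component

A local limit identifies the giant only if the large components coalesce; see [Ho]. We prove that they do by switching between components, where the simplicity constraint plays no role.

Give the vertices fixed nonnegative weights, of total $\omega$. The *head side* and *tail side* of a directed edge $e$ are the components of its head and its tail in $G-e$. A *$K$-bridge* is a bridge both of whose sides have weight at least $K$. Let $\beta_K$ be the largest number of $K$-bridges in any of the graphs $G$ and $G-e$, for $e\in E(G)$.

An *$(R,K)$-chain* is a sequence of $2R$ disjoint connected vertex sets in which consecutive sets are adjacent, and each set has weight less than $K$ and exactly two outgoing edges. The edge joining the two middle sets is a *chain edge*.

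**Lemma 8.** *In any multigraph, $\beta_K\le4R\omega/K+O(R)+\#\{(R,K)\text{-chain edges}\}$.*

*Proof.* Deleting the $K$-bridges leaves connected pieces, which these bridges join into a forest. Each leaf piece has weight at least $K$, and pieces of degree at least 3 are no more numerous than leaves. So at most $2\omega/K$ pieces have weight at least $K$ or degree at least 3.

The forest therefore splits into at most $2\omega/K$ paths whose inner pieces have degree 2 and weight less than $K$. All but $2R$ edges of each path are chain edges. If we work in $G-e$, only $O(R)$ of these chains contain an end of $e$, and the others are chains of $G$. ∎

Call $Y_{n,K}\geq 0$ *negligible compared with* $b_n$ if $\lim_{K\to\infty}\limsup_n\mathbb EY_{n,K}/b_n=0$.

**Lemma 9.** *Suppose $\beta_K$ is negligible compared with $m_c$. Suppose there is $\varepsilon>0$ such that, for every $K$, with high probability at least $\varepsilon m_c$ of the $c$-edges have head side of weight at least $K$, and likewise for tail sides. Then there is a component $C_c$ such that the number of $c$-edges in other components of weight at least $2K$ is negligible compared with $m_c$.*

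*Proof.* Let $E^+$ and $E^-$ be the two sets of edges in the hypothesis. Take $e=(a,b)\in E^+$ and $f=(x,y)\in E^-$ in different components, and switch them to obtain $G'$.

If $e$ or $f$ is a bridge, then $(x,b)$ is a $K$-bridge of $G'$. Otherwise it is a $K$-bridge of $G'-ay$. So the number $Y$ of such pairs satisfies $\mathbb EY\le4m_c\mathbb E\beta_K$.

By averaging over $f$, some component $C_c$ contains all but $Y/(\varepsilon m_c)$ edges of $E^+$. Also $|E^-\setminus C_c|\,|E^+\cap C_c|\le Y$. Every $c$-edge in a component of weight at least $2K$ lies in $E^+\cup E^-$, and the lemma follows. ∎

Call a rooted tree *thin* if it has an infinite path from the root such that all subtrees hanging off the path are small. In a tree, a chain edge starts such a path of length at least $R-1$. By König's lemma, the events that these finite paths exist decrease to the event of being thin. They do not depend on $K$. So Lemma 8 will make $\beta_K$ negligible once thin trees are excluded from the local limit.

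We also need a standard fact about one-type processes.

**Fact.** Let $f$ be a power series with nonnegative coefficients and $f(1)\le1$, other than the identity. Let $\xi$ be its least fixed point in $[0,1]$. If $\xi<1$, convexity gives $f'(\xi)<1$. This has two consequences.

1. Consider the Galton–Watson tree with offspring function $f$, in which the missing probability produces $\infty$-leaves. It is almost surely not thin. This is clear if $\xi=1$, and otherwise the probability $s$ of being thin satisfies $s=f'(\xi)s$.
2. If $f_n\to f$ coefficientwise, where $f_n$ has nonnegative coefficients and $f_n(1)\le1$, then the least fixed points converge to $\xi$.

## 6. Proof of Theorem 3(a)

Irreducibility gives $m_c=\Omega(n)$ for all $c$. For sparse $c$, Proposition 7 gives a limit law $\mathbb P_c$ for the pair $(T^-,T^+)$ of trees seen from the tail and from the head of a uniform $c$-edge. If either root is plain, this law is read off from $\mathbf T$. The remaining probability lies on $(\infty,\infty)$. An edge with two plain ends is free, so:

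$(*)$ Given $T^-$, and given that both roots are plain, $T^+$ has law $Q_c$ conditioned on having a plain root.

Call an edge *inner* if its ends, and all their neighbours in its layer, are plain.

**Lemma 10.** *For sparse $c$ and all events $\mathcal A,\mathcal B$,*
$$\mathbb P_c(T^-\in\mathcal A,\ T^+\in\mathcal B)\ \ge\ \mathbb P_c(T^-\in\mathcal A,\ \text{inner})\ \mathbb P_c(T^+\in\mathcal B).$$

*Proof.* First let $\mathcal A,\mathcal B$ depend on $(R,D)$-explorations. Take a $c$-edge $e$ whose exploration has no cycle and whose tail exploration is in $\mathcal A$. Require that its ends and their neighbours in the layer have degree at most $D'$. Take a $c$-edge $f$ whose exploration has no cycle and whose head exploration is in $\mathcal B$.

For each $e$, all but boundedly many $f$ give a valid switching that disturbs neither exploration. The first new edge then has tail exploration in $\mathcal A$ and head exploration in $\mathcal B$. Count pairs, divide by $m_c^2$, and let $n\to\infty$ and then $D'\to\infty$. The general case follows by the monotone class theorem. ∎

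Call $c$ *dead* if it is sparse and $T^+$ is $\mathbb P_c$-almost surely small.

**Lemma 11.** *Either all colours are dead, or none is. In the second case, whenever $\pi(\mathbf d)>0$, with positive probability $\mathbf T$ has root degree $\mathbf d$ and is not small.*

*Proof.* Let $c$ be dead and $c\to c'$. With positive probability, a $c$-edge $(a,v)$ is followed by a $c'$-edge $(v,b)$ with $b\neq a$. Then $v$, $b$ and all their neighbours are plain, except possibly $a$. If the two edges are in the same layer, then $(b,v)$ is also a $c$-edge, so $a$ is plain too. Thus $(v,b)$ is inner, and $c'$ is sparse.

Apply Lemma 10 to $c'$, with $\mathcal A$ the event that the root is plain and has a child edge of colour $\bar c$. If $c'$ were not dead, a positive proportion of $c$-edges would have a head tree that is not small. So $c'$ is dead. Irreducibility gives the first claim.

If the second claim failed for $\mathbf d$, the edges at vertices of degree $\mathbf d$ would almost surely be inner. Lemma 10, with $\mathcal B$ the event of not being small, gives a contradiction. ∎

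**Lemma 12.** *Under every $Q_c$, and hence under every $\mathbb P_c$, thin trees have probability zero.*

*Proof.* Put $\rho_c=Q_c(\text{not small})$ and $s_c=Q_c(\text{thin})$, and suppose $s\ne0$. Call $c$ *tame* if $\lambda_c>0$ and $Q_c$-almost every tree is small or thin. Every colour occurring in the tree of a tame colour is tame.

We first find a tame colour with $s_c>0$. Let $J_{cc'}$ be the $Q_c$-expected number of free child half-edges of colour $c'$ at the root for which all the other subtrees of the root are small. Then $s=Js$ and $\rho\ge J\rho$. Equality in row $c$ means that a tree that is not small almost surely has a plain root with exactly one non-small subtree, attached by a free half-edge.

Let $c$ attain $\alpha=\max s_c/\rho_c$, the maximum being over colours with $\rho_c>0$. Then
$$\alpha\rho_c=(Js)_c\le\alpha(J\rho)_c\le\alpha\rho_c .$$
So equality holds in row $c$, and every $c'$ with $J_{cc'}\rho_{c'}>0$ also attains the maximum. By iteration, $c$ is tame.

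Let $\mathcal A$ be the event that the root $v$ of $T^-$ is plain and has a plain child $u$ such that $(u,v)$ has a tame colour. Let $\mathcal D$ be the set of sparse colours with $\mathbb P_c(T^-\in\mathcal A)>0$. It is nonempty, by the tame colour just found, and its members are tame.

By $(*)$ applied to $(u,v)$, an edge with $T^-\in\mathcal A$ is almost surely inner. By $(*)$ applied to the edge itself, $Q_c(\mathcal B)=0$ implies $\mathbb P_c(T^-\in\mathcal A,T^+\in\mathcal B)=0$. Lemma 10 now gives
$$Q_c(\mathcal B)=0\ \Longrightarrow\ \mathbb P_c(T^+\in\mathcal B)=0\qquad(c\in\mathcal D).\tag7$$

Let $c\in\mathcal D$ and $c\to c'$. With positive $\mathbb P_c$-probability, the root of $T^+$ is marked $\infty$ or has a child edge of colour $c'$. By (7) and tameness, such a child edge has positive $Q_c$-probability. Hence $c'\in\mathcal D$.

By irreducibility, $\mathcal D$ contains every colour, and every colour occurs with positive probability under every $Q_c$. So all $\rho_c$ are positive. Tameness then forbids a vertex with two children. The successive colours thus form an irreducible finite Markov chain, killed at childless vertices. It survives with positive probability, so it is never killed.

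By (7), the head of a uniform edge has degree 2 with probability tending to 1. All layers are sparse, so $M=o(n)$, a contradiction. ∎

**Completion of the proof.** By Proposition 7, the proportion of vertices in components of order at least $2K$ tends to a limit that decreases to $\theta$ as $K\to\infty$. If all colours are dead, then $\theta=0$ and $L_1=o(n)$.

Suppose no colour is dead. Then $\theta>0$, by Lemma 11 or because the root of $\mathbf T$ can be marked $\infty$. Give every vertex weight 1. By (6) and Lemmas 8 and 12, $\beta_K$ is negligible compared with $n$. So Lemma 9 provides a component $C_c$ for each sparse colour.

Let $c$ be dense. Switching two $c$-edges in different components produces two edges that form a cut. At most $2n$ edges lie in cuts of size at most 2, since all of them lie in the union of a maximal spanning forest and a maximal spanning forest of the remaining edges. So the expected number of pairs of $c$-edges in different components is $O(n^2)$. Hence one component $C_c$ contains all but $o(n)$ of the $c$-edges.

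Let $c\to c'$. With high probability, the vertices in components of order at least $2K$ contribute at least $\varepsilon n$ to (2), with $\varepsilon>0$ independent of $K$. This follows from Lemma 11 if some $\mathbf d$ with $\pi(\mathbf d)>0$ contributes. Otherwise it holds because vertices of degree at most $2K$ contribute $o(n)$.

If $C_c\ne C_{c'}$, each of these vertices lies outside one of the two components, which gives at least $\varepsilon n$ exceptional edges. So all the $C_c$ coincide, with probability tending to 1 as $n\to\infty$ and then $K\to\infty$. The number of vertices in other components of order at least $2K$ is therefore negligible compared with $n$. Thus $L_1/n\to\theta$ and $L_2/n\to0$.

It remains to prove the criterion. If the degrees are not uniformly integrable, some colour is not dead, so $\theta>0$. If they are, the hubs have total degree $o(n)$, and $\mathbf T$ is the usual edge-biased branching process. It is irreducible, and it is nonsingular because $M=\Omega(n)$. Such a process survives with positive probability exactly when its mean matrix has spectral radius greater than 1 [Ha, Chapter II]. Infinite entries are handled by truncation. ∎

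## 7. Proof of Theorem 3(b)

Let $V^*$ be the set of vertices of degree other than 2. Give $v\in V^*$ weight $d_v$, and all other vertices weight 0. The *kernel* is the multigraph on $V^*$ obtained by suppressing the vertices of degree 2 and discarding cycle components.

**Reduction to a pairing.** Call a half-edge at $V^*$ *bad* if it leads back to $V^*$ in at most two steps. Its edge can be switched with any of the $\Omega(n)$ edges of its colour at distance at least 3 from $V^*$. Both new edges have an end within distance 1 of $V^*$. So the expected number of bad half-edges is $O(M^2/n)=o(M)$.

Condition on the edges meeting $V^*$, and assume that $o(M)$ half-edges are bad. What remains is a uniform simple multipartite graph with degrees at most 2. It has $(1-o(1))M$ vertices of degree 1, which we call *ends*. They correspond to the half-edges at $V^*$ that are not bad. With bounded degrees, a uniform pairing is simple with probability bounded away from zero [GM]. So we may work with the pairing.

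**Following a path.** Follow a path from an unpaired half-edge. While only $o(n)$ half-edges have been used, colour $c$ is followed by colour $c'$ with probability $P_{cc'}+o(1)$, for a fixed stochastic matrix $P$. By (2), $P$ is irreducible. Its stationary law is $\lim m_c/(2n)$.

Stop on reaching an end or a previously seen vertex, or after $u$ steps, where $n/M\ll u\ll n$. Let $N_c$ be the expected number of steps of colour $c$, and let $N_+=\sum_cN_c$. Before step $u$, each step stops the path with probability $o(1)$. Hence $N_+\to\infty$ and
$$N_{c'}=\sum_cN_cP_{cc'}+o(N_+).$$
It follows that $N_c\sim N_+m_c/(2n)$.

A step of colour $c$ hits a given unused end of colour $\bar c$ with probability $(1+o(1))/m_c$. So every unused end, whatever its colour, is reached with probability $(1+o(1))N_+/(2n)$. Summing over the ends gives $N_+=O(n/M)$. The other two ways of stopping therefore have probability $O(N_+/n+N_+/u)=o(1)$.

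Thus the path arrives at an asymptotically uniform end. Its length exceeds $An/M$ with probability $O(1/A)+o(1)$.

**Conclusion.** Explore the kernel in both directions from a uniform vertex with a given degree vector of positive frequency, or from a uniform kernel edge. By the above, the limit is a pair of independent Galton–Watson trees with offspring function $\sum\sigma_ks^{k-1}$.

Explorations from two independent starting points are asymptotically independent, and are disjoint apart from $\infty$-leaves. So empirical frequencies converge in probability, and each component of bounded weight has $o(n)$ vertices. The proportion of vertices in components of weight at least $2K$ tends to $1-\xi^2$ as $n\to\infty$ and then $K\to\infty$. This finishes the case $\xi=1$.

Let $\xi<1$. By the Fact and Lemma 8, the quantity $\beta_K$ for the kernel is negligible compared with $M$. A set of $\delta M$ kernel edges corresponds to at most $\delta An$ edges of $G$, apart from edges on paths longer than $An/M$. The expected number of the latter is $O(n/A)+o(n)$. So $\beta_K$ for $G$ is negligible compared with $n$, and Lemma 9 applies to every colour.

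If $c\to c'$, then $\Omega(n)$ vertices of degree 2 have half-edges of colours $\bar c$ and $c'$. A proportion at least $1-\xi^2-o(1)$ of them lie in components of weight at least $2K$. So the components $C_c$ coincide, as in Section 6. ∎

## 8. Proof of Theorem 4

Let $G^\circ$ be the subgraph induced on $A'\cup B$. It has $a$ edges. A component of $G^\circ$ of mass $x$ lies in a component of $G$ of order $xm+O(a)$. So it suffices to study masses. If $k_j$ is the degree of $j$ in $G^\circ$, counting the ways to attach the leaves gives
$$\mathbb P(G^\circ)\ \propto\ \prod_{j\in B}d_j(d_j-1)\cdots(d_j-k_j+1).\tag8$$

**The case $\tau\to0$.** Let $i\in A$ have degree $\Delta_A$, and condition on the edges of $G^\circ$ not at $i$. By (8), the neighbourhood $S$ of $i$ has probability proportional to $\prod_{j\in S}u_j$, where $u\le w$ and $\sum(w_j-u_j)\le a/m$.

Let $U$ be the set of the $\Delta_A$ most massive vertices, and put $r=|U\setminus S|=|S\setminus U|$. Exchanging an element of $U\setminus S$ with one of $S\setminus U$ gives
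$$\mathbb E[r\,u(U\setminus S)]\le\Delta_A\tau .$$
Given $r$, elements of $U$ with larger $u_j$ are less likely to be missed. Hence $\mathbb E[u(U\setminus S)\mid r]\le r/\Delta_A$. By Cauchy–Schwarz, these bounds give $\mathbb Eu(U\setminus S)\le\sqrt\tau$. So $S$ has mass $1-o(1)$, as required.

From now on assume $\lim\tau>0$.

**Comparison with independent sets.** Let $\widehat G$ be the graph in which each $i\in A'$ has neighbourhood $S_i$. Let each of its edges choose a uniform half-edge at its end in $B$. By (8), $G^\circ$ is distributed as $\widehat G$ conditioned on these choices being distinct.

For $u$ as above and $d\le\Delta_A$, we have $d\,e_d(u)\ge(\tau-a/m)e_{d-1}(u)$. So all partial derivatives of $\log e_d$ at such points are $O(d)$. This gives
$$\mathbb P(j\in S_i)=O(d_iw_j),\qquad e_d(u)/e_d(w)\ge e^{-O(da/m)}.$$
Exposing the $S_i$ in turn, we see that the choices are distinct with probability at least $e^{-O(a^2/m)}=e^{-o(a)}$.

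The edge set of $\widehat G$ has the real stable generating polynomial $\prod_ie_{d_i}((w_jz_{ij})_j)$, up to normalisation. It is homogeneous of degree $a$. For such measures, Pemantle and Peres [PP, Theorem 3.1] proved that every 1-Lipschitz function $\psi$ satisfies
$$\mathbb P(\psi-\mathbb E\psi\ge y)\le e^{-y^2/(8a)}.$$
So any statistic that changes by $O(1)$ when one edge is added or removed is, in $G^\circ$, within $o(a)$ of its mean in $\widehat G$.

**The local limit.** Fix a large continuity point $C$ of the law of $X$, and call $j$ *light* if $x_j\le C$. In $\widehat G$, first reveal the sets of the big vertices, and call their elements *covered*. By the same concentration inequality, the measure $\sum w_j\delta_{x_j}$ over uncovered light vertices converges to $\mathbb E[H;\,X\in\cdot\,,\,X\le C]$.

Now explore from a $w$-random vertex, treating vertices that are covered or not light as $\infty$-leaves. A light vertex $j$ lies in a given set of size $d$ with probability $(1+o(1))w_j\,d\chi_{d-1}/\chi_d$. So the numbers of such sets containing $j$ are asymptotically independent Poisson variables, with means $x_jd\alpha_d\chi_{d-1}/\chi_d$. By the choice of $D_n$, sets of size between $D$ and $D_n$ can be ignored as $D\to\infty$.

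The other $d-1$ members of such a set are asymptotically independent samples from $w$, conditioned on being distinct. That event has limiting probability $\chi_{d-1}$.

As $C\to\infty$ we obtain a Galton–Watson tree which is small with probability $\xi$, as defined by (3). Because of the Poisson numbers, its offspring function is not the identity. By the Fact, it has no thin subtree.

**Small components.** Fix $K$. Suppose a non-light $j$ lies in a component of $G^\circ$ of order less than $K$. Switch one of its at least $d_j-K$ leaf edges with one of the at least $a-K^2$ edges of $G^\circ$ in other components. There are at most $Km$ possible resulting pairs. So this event has probability $O(K/x_j)$.

Hence the components of order less than $K$ that contain a non-light vertex have expected total mass $O(K^2/C)$. Every other component of order less than $K$ has mass at most $KC/a$. Let $C\to\infty$. We find that the components of order less than $K$ each have mass $o(1)$, and that their total mass tends to a limit which increases to $\xi$ as $K\to\infty$. This finishes the case $\xi=1$.

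**Bridges.** Apply the proof of Lemma 8 to $G^\circ$, with weight 1 on each non-isolated vertex. All but $O(Ra/K)$ of the $K$-bridges are middle edges of the chains constructed there. The end $j\in B$ of such a bridge has degree at least 2, and is the end of at most two such bridges. We count them in three groups.

- There are at most $a/C$ non-light vertices, so $O(Ra/C)$ of these chains contain one.
- In $\widehat G$, the expected number of $j$ with $x_j<\delta$ and degree at least 2 is $O(\sum_{x_j<\delta}x_j^2)=O(\delta a)$.
- The number of remaining ends $j$ is at most $a/\delta$ times their mass. The limit superior of this mass tends to 0 as $R\to\infty$, uniformly in $K$ and $C$, because there are no thin subtrees.

The last two bounds concern local statistics, so they transfer to $G^\circ$. Let $n$, $C$, $K$, $R$ and $1/\delta$ tend to infinity in this order. The number of $K$-bridges of $G^\circ$ is negligible compared with $a$.

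**Uniqueness.** Let $\xi<1$, and call a component of $G^\circ$ *large* if it has order at least $2K$. With high probability at least $\varepsilon m$ leaves of $A$ are attached to large components, where $\varepsilon=(1-\xi)/2$.

Let $y$ be the number of edges in large components. Switching one of these leaf edges with an edge of $G^\circ$ in a component that is not large creates an edge in a large component. So $\varepsilon\,\mathbb E(a-y)\le\mathbb Ey+o(a)$. Since $y$ is concentrated, $y\ge\varepsilon a/3$ with high probability.

Direct edges from $A$ to $B$. At a vertex of $A'$ in a large component, at most one edge has tail side of order less than $K$ in $G^\circ$. So at least $\varepsilon a/6$ edges have tail side of order at least $K$.

Switching such an edge with a leaf edge at a different large component creates a $K$-bridge of $G^\circ$. The number of such pairs is therefore negligible compared with $am$. By averaging, one component carries all but a negligible part of the mass of the large components. ∎

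## 9. Proof of Theorem 1

We may pass to subsequences. If $m/n\to\infty$, then $W/n\to\infty$ and so $\xi\to0$. Theorem 3 gives $\theta=1$, as required. So assume $m=O(n)$.

**The boundary case.** By Koren's theorem [K], the convex hull of the graphical sequences is defined by the inequalities
$$\sum_{v\in S}d_v-\sum_{v\in T}d_v\le|S|(n-1-|T|),\qquad S\cap T=\emptyset,\quad S\cup T\neq\emptyset.$$
Suppose one is tight. Then $S\ne\emptyset$. In every realisation, fractional or not, each vertex of $S$ is fully joined to all other vertices outside $T$, and $T$ has neighbours only in $S$. So $G$ is connected. Since $G$ is not a star, some $p_{uv}$ equals 1. Thus $W=\infty$ and the theorem holds.

**Product forms.** Otherwise some fractional realisation has all entries in $(0,1)$. Lagrange multipliers then give $p_{uv}=x_ux_v/(1+x_ux_v)$ with all $x_u>0$.

Put $\eta=\Delta/n$ and $t=\lceil n\eta^{1/4}\rceil$. Ordinary degrees are then $O(\eta^{-1/4})$. Let $D_0$ be their sum.

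The marginals $p_{uv}$ can be realised by a plan with full support. The concavity in Lemma 6 shows that $\ell^*>0$, since $-\ell\log\ell$ has infinite slope at 0. Entropy has infinite slope at the boundary, so the optimal plan has full support. Hence there are $y_u>0$ such that
$$p^*_{uu'}=\frac{y_uy_{u'}}{1+y_uy_{u'}},\qquad\mu^*_v(S)\propto\frac{z^{k_v}}{k_v!}\prod_{u\in S}y_u,\qquad z=e^{\varphi'(\ell^*)}=\sqrt{\ell^*}.$$

Let $Y=z+\sum_uy_u$ and $\zeta=z/Y$. The law $\mu_v^*$ arises from $d_v$ independent draws, each giving hub $u$ with probability $y_u/Y$ and a blank with probability $\zeta$, conditioned on no hub being drawn twice. Conditioning on all draws but one shows that $\mu_v^*(u\in S)\ge y_u/Y$. Summing over $v$ gives $y_u/Y\le2\eta$.

So the conditioning event has probability $1-o(1)$, even given one draw. Uniformly over ordinary $v$ and hubs $u$,
$$\mu_v^*(u\in S)\sim d_vy_u/Y,\qquad\mathbb Ek_v\sim d_v\zeta,\qquad\mu_v^*(\emptyset)\sim\zeta^{d_v},\qquad\ell^*\sim\zeta D_0.\tag9$$

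Next let $X=\sum_ux_u$, summed over all vertices, and let $x_0$ be the least $x_u$. The least entry in each row of $p$ is at most $\Delta/(n-1)$, and $x_0X\ge1$. Hence $x_u\le2\eta X$ for all $u$. It follows that
$$W\sim X^2,\qquad x_v\sim d_v/X\ \text{ uniformly over ordinary }v.\tag{10}$$

**Comparing the two solutions.** For ordinary $v$, put $y_v=\mathbb Ek_v/z\sim d_v/Y$. Both $x_v$ and $y_v$ are $o(1)$, since $X^2$ and $Y^2$ are $\Omega(n)$. Let $p'$ be the matrix given by the marginals of the optimal plan on pairs meeting a hub, and by $y_uy_v$ on pairs of ordinary vertices.

The row sums of $p'$ are $d_u$ at hubs and $d_v-y_v^2$ at ordinary vertices. By (9), $\operatorname{logit}p'_{uv}=\log(y_uy_v)+o(1)$ uniformly. Therefore
$$\sum_{u\ne v}(p_{uv}-p'_{uv})(\operatorname{logit}p_{uv}-\operatorname{logit}p'_{uv})=2\sum_{v\text{ ordinary}}y_v^2\log\frac{x_v}{y_v}+o(n)\le o(n),$$
using $y^2\log(x/y)\le xy$.

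Each term on the left is at least $(p_{uv}-p'_{uv})^2/(p_{uv}+p'_{uv})$. By Cauchy–Schwarz, $\sum|p_{uv}-p'_{uv}|=o(n)$. Summing over ordinary pairs and using (10) gives $\ell^*=D_0^2/W+o(n)$. Hence
$$\zeta=D_0/W+o(1).\tag{11}$$

**Case 1: $M=\Omega(n)$ and $\sum(d_v-1)=\Omega(n)$.** Theorem 3(a) applies. If $\zeta\to0$, then $\theta=1$ by (9), and $\xi\to0$ because $W/n\to\infty$.

Otherwise, write $\zeta$ also for its limit. By (9) and (11), $g(s)=\sum_d\pi(d)(\zeta s)^d$ and $\lambda=\zeta^2\lim W/n$. The substitution $\xi=\zeta s$ turns $\lambda s=g'(s)$ into the limit of the equation in Theorem 1. The limiting equation is not an identity, since $W\geq 2m$ and $M=\Omega(n)$. The Fact gives convergence of the least roots.

In the two remaining cases the hubs have total degree $o(n)$. So $\zeta\to1$ and $W\sim2m$.

**Case 2: $\sum(d_v-1)=o(n)$.** Here $L_1=o(n)$. There are $n-o(n)$ leaves and $W\sim n$, so $\xi\to1$, as required.

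**Case 3: $M=o(n)$.** The vertices of degree 2 have a common multiplier $x_2\sim2/X$, and $x_ux_2=o(1)$ for all $u$. Thus $d_u\ge(1-o(1))nx_ux_2$, which gives $x_u=O(d_u/\sqrt n)$. Split the following sum according to how many of $u,v$ have degree 2:
$$W-2m=\sum_{u\ne v}x_ux_vp_{uv}=O(1)+o(M)+O(M^2/n)=o(M).$$
After cancelling the terms with $d_v=2$, the equation of Theorem 1 becomes
$$\sum_{d_v\ne2}d_v\xi^{d_v-1}=(1+o(1))M\xi .$$
The Fact and Theorem 3(b) finish the proof. ∎
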